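# On Bourgain–Brezis Inequalities in Classical and Quantum Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that an integrable vector field belongs to a critical Besov space of negative order as soon as its divergence, its curl, or any other cocanceling derivative has the corresponding regularity. The estimate holds on Euclidean spaces, on tori and on their noncommutative deformations, with the same constant. It answers a question of Bourgain and Brezis: Hodge systems have bounded solutions in the critical spaces $\dot W^{n/p,p}(\mathbb R^n)$, for all $1<p<\infty$ and all degrees $1\le l\le n-1$. It also gives the Gagliardo–Nirenberg–Sobolev inequality on quantum tori, with its Lorentz and Besov refinements, for every elliptic canceling operator.

**Contents.** 1. Introduction. 2. Notation, function spaces and results. 3. Convolution with a Gaussian. 4. Proofs. Appendix A. Operator inequalities.

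## 1. Introduction

Limiting Sobolev inequalities describe a gain of integrability which comes from the structure of a differential operator and is invisible to singular integral theory. The oldest is the inequality $\|u\|_{n/(n-1)}\le C\|\nabla u\|_1$ of Gagliardo and Nirenberg. Bourgain and Brezis [5, 6] found a counterpart at the other end of the Lebesgue scale. The space $\dot W^{1,n}(\mathbb R^n)$ contains unbounded functions, and yet for every $l$-form $X$ with coefficients in this space, $1\le l\le n-1$, the system

$$\mathrm dY=\mathrm dX \tag{1}$$

has a solution in $\dot W^{1,n}\cap L^\infty$. They asked in [6] whether this remains true for $\dot W^{2,n/2}$, and more generally for $\dot W^{s,p}$ with $sp=n$.

For $p=2$ one can compute with the logarithmic kernel, see Maz'ya [14] and Mironescu [15]. Bousquet, Mironescu and Russ [7] treated $l=n-1$ in a range of Triebel–Lizorkin spaces. To our knowledge, the most general result is that of Bousquet, Russ, Wang and Yung [8], who gave a positive answer when $l>n-p$. We remove this condition. For instance, every vector field in $\dot W^{2,3/2}(\mathbb R^3)$ has the same curl as a bounded field of the same space.

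A second question concerns noncommutative spaces. Sobolev spaces on the quantum tori $\mathbb T^n_\theta$ were studied by Xiong, Xu and Yin [22], whose critical Sobolev embeddings require $p>1$. The classical proofs for $p=1$ use slices or level sets, and neither transfers directly to operators. We prove that for $n\ge2$

$$\|x-\tau(x)\|_{L_{n/(n-1)}(\mathbb T^n_\theta)}\le C_n\sum_{i=1}^n\|\partial_ix\|_{L_1(\mathbb T^n_\theta)}, \tag{2}$$

with a constant independent of $\theta$.

Lafleche [13] proved the analogue of (2) in the quantum phase space. He convolves an operator with a Gaussian, in the sense of Werner [21], and estimates the remainder in trace norm. At the Planck scale, the inclusions between Schatten classes convert this trace norm into the target norm at exactly the critical cost. On $\mathbb R^n$ or on a quantum torus, Lebesgue spaces are not nested in this way. We use the same convolution, and our argument has a similar step at every scale, with Werner's convolution inequality performing the conversion. The remainder is chosen so that its trace norms telescope over the scales.

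This choice is borrowed from Stolyarov [18] and from the martingale model of Ayoush, Stolyarov and Wojciechowski [3]. These authors measure the decrease of the $L^1$ norm under averaging, and observe that a constrained field cannot concentrate where this decrease is small. Their proofs classify the cubes of a tree. We obtain instead a single inequality between global norms, Proposition 4.1. It makes sense for operators, and it allows a right-hand side in the constraint, which is what Equation (1) requires.

## 2. Notation, function spaces and results

### 2.1. Classical spaces

Fix a smooth function $\omega$ supported in $\{1/2\le|\xi|\le2\}$ with $\sum_{j\in\mathbb Z}\omega(2^{-j}\xi)=1$ for $\xi\neq0$. Let $\triangle_j$ be the convolution operator with symbol $\omega(2^{-j}\xi)$. The homogeneous Besov and Triebel–Lizorkin norms on $\mathbb R^n$ are

$$\|f\|_{\dot B^\sigma_{q,r}}=\big\|2^{j\sigma}\triangle_jf\big\|_{\ell^r(L^q)},\qquad \|f\|_{\dot F^\sigma_{q,r}}=\big\|2^{j\sigma}\triangle_jf\big\|_{L^q(\ell^r)} .$$

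Elements of these spaces, and identities between them, are understood modulo polynomials. For $1<p<\infty$, the space $\dot W^{s,p}$ is $\dot F^s_{p,2}$ if $s$ is an integer and $\dot F^s_{p,p}$ otherwise. We refer to [19] for these facts.

### 2.2. Quantum spaces

Let $\mathcal M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. Its Lebesgue spaces $L_q$ have norms $\|x\|_q=\tau(|x|^q)^{1/q}$, and $L_\infty=\mathcal M$, see [17]. Let $\alpha$ be a weak-$*$ continuous action of $\mathbb R^n$ by trace-preserving automorphisms. Derivatives and convolutions are defined by

$$\partial_ix=-\partial_{y_i}\alpha_y(x)\big|_{y=0},\qquad \phi\star x=\int_{\mathbb R^n}\phi(y)\,\alpha_y(x)\,\mathrm dy .$$

Put $Q=[0,1)^n$, and let $J$ be either $\mathbb Z$ or $\{0,1,2,\dots\}$. Our only assumption is

$$\mathbf 1_{2^{-j}Q}\star x\le\tau(x)\,1\qquad\text{for all } j\in J \text{ and } 0\le x\in L_1. \tag{W}$$

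It holds in the following cases.

- **Quantum tori.** The algebra $\mathbb T^n_\theta$ is generated by unitaries satisfying $U_iU_k=e^{2\pi i\theta_{ik}}U_kU_i$, and $\alpha_yU^m=e^{-2\pi i\,m\cdot y}U^m$. Then $\mathbf 1_Q\star x=\tau(x)1$, and $J=\{0,1,\dots\}$.
- **The quantum phase space.** Here $n=2d$, $\mathcal M=B(L^2(\mathbb R^d))$, $\tau=(2\pi\hbar)^d\operatorname{Tr}$, and $\alpha$ is conjugation by the Weyl operators. The derivatives are $[\nabla,\cdot]$ and $[x/i\hbar,\cdot]$, as in [13]. Werner's identity [21] reads $1\star x=\tau(x)1$, and $J=\mathbb Z$.
- **Quantum Euclidean spaces** $\mathbb R^n_\theta$, see [10]. Up to a linear change of variables, these are tensor products of $L^\infty(\mathbb R^{n-2d})$ with the previous example. We normalize the trace by $1\star x=\tau(x)1$, and $J=\mathbb Z$.

The choice $\theta=0$ gives $\mathbb T^n$ and $\mathbb R^n$.

Let $g_t(y)=(4\pi t)^{-n/2}e^{-|y|^2/4t}$ and $P_tx=g_t\star x$. For $\sigma>0$ we set

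$$\|x\|_{\mathcal B^{-\sigma}_{q,r}}=\Big\|\big(2^{-j\sigma}\|P_{4^{-j}}x\|_q\big)_{j\in J}\Big\|_{\ell^r}. \tag{3}$$

This is equivalent to the norm of $\dot B^{-\sigma}_{q,r}$ on $\mathbb R^n$, and to the norm of the Besov space $B^{-\sigma}_{q,r}(\mathbb T^n_\theta)$ of [22], see Section 3. For a vector $F=(F_1,\dots,F_N)$ we write $\|F\|_q=\sum_i\|F_i\|_q$.

### 2.3. Limiting inequalities

Consider an operator $L=\sum_{|\beta|=k}L_\beta\partial^\beta$ of order $k\ge1$, where the $L_\beta$ are constant matrices with $N$ columns. Its symbol is $L(\xi)=\sum L_\beta\xi^\beta$. Following Van Schaftingen [20], we call $L$ *cocanceling* if

$$\bigcap_{\xi\in\mathbb R^n}\ker L(\xi)=\{0\}.$$

The divergence is cocanceling, and so is the curl when $n\ge2$.

**Theorem 1 (Bourgain–Brezis inequalities in Besov spaces).** *Let $L$ be cocanceling, $1<q\le\infty$, $1\le r\le\infty$ and $s=n/q'$. There is a constant $C$ depending only on $n$, $L$ and $q$ such that, under assumption (W), every $F\in L_1^N$ satisfies*

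$$\|F\|_{\mathcal B^{-s}_{q,r}}\le C\|F\|_1+C\|LF\|_{\mathcal B^{-s-k}_{q,r}}. \tag{4}$$

In (4), $P_tLF$ stands for $LP_tF$. The constant depends neither on $\theta$ nor on $\hbar$.

**Remark 2.1.** On $\mathbb R^n$ and for $LF=0$, Inequality (4) is a theorem of Stolyarov [18]. See also Hernandez and Spector [11] for the divergence. The assumption on $L$ is necessary when $r<\infty$: if $v\ne0$ lies in all the kernels, then $F=g_1v$ satisfies $LF=0$, and the left-hand side is infinite on $\mathbb R^n$.

An operator $A=\sum_{|\beta|=m}A_\beta\partial^\beta$ is *elliptic* if $A(\xi)$ is injective for all $\xi\ne0$, and *canceling* if $\bigcap_{\xi\neq0}\operatorname{Ran}A(\xi)=\{0\}$. For $n\ge2$, examples are $\nabla^m$ and the symmetric gradient. We write $L_{q,1}$ for the Lorentz space, and we define $\triangle_j$ on $\mathcal M$ by convolution with the same kernel as above.

**Theorem 2 (Sobolev inequalities with $L_1$ data).** *Let $n\ge2$ and let $A$ be elliptic and canceling of order $m$. Let $u$ be a vector of operators on $\mathbb R^n_\theta$ or $\mathbb T^n_\theta$ whose derivatives of order at most $m$ lie in $L_1$. Then for $1<q\le\infty$*

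$$\sum_{j\in J}2^{j(m-n/q')}\|\triangle_ju\|_q\le C\|Au\|_1. \tag{5}$$

*Moreover, if $v$ is a component of $\partial^\gamma u$ with $|\gamma|=m-1$, then*

$$\|v\|_{L_{n/(n-1),1}}\le C\|Au\|_1, \tag{6}$$

*where on the torus $v$ is replaced by $v-\tau(v)$. The constants are independent of $\theta$.*

Taking $A=\nabla$ gives (2), and the noncommutative forms of the refinements due to Alvino [2] and Kolyada [12]. Taking $A=\nabla^n$ and $q=\infty$ gives $W^{n,1}(\mathbb T^n_\theta)\subset L_\infty$. For $\theta=0$, Theorem 2 is known [18, 20].

In the commutative case there is also a version of Theorem 1 for Triebel–Lizorkin spaces, in which the third index improves.

**Theorem 3 (Bourgain–Brezis inequalities in Triebel–Lizorkin spaces).** *Let $L$ be cocanceling, $1<q<\infty$ and $s=n/q'$. Then every $F\in L^1(\mathbb R^n)^N$ satisfies*

$$\|F\|_{\dot F^{-s}_{q,1}}\le C\|F\|_1+C\|LF\|_{\dot F^{-s-k}_{q,\infty}}. \tag{7}$$

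### 2.4. Bounded solutions of Hodge systems

The exterior derivative $\mathrm d=\sum_i\mathrm dy_i\wedge\partial_i$ is defined on $\mathbb T^n_\theta$ as on $\mathbb R^n$. It satisfies $\mathrm d^2=0$ because the $\partial_i$ commute.

**Theorem 4 (Hodge systems).** *Let $1<p,r<\infty$, $s=n/p$ and $1\le l\le n-1$. Let $E$ be one of the spaces*

$$\dot F^s_{p,r}(\mathbb R^n),\qquad \dot B^s_{p,r}(\mathbb R^n),\qquad B^s_{p,r}(\mathbb T^n_\theta).$$

*For every $l$-form $X$ with coefficients in $E$, there is an $l$-form $Y$ with coefficients in $E\cap L_\infty$ such that*

$$\mathrm dY=\mathrm dX,\qquad \|Y\|_\infty+\|Y\|_E\le C\|X\|_E,$$

*where $C$ depends only on $n$, $p$ and $r$.*

The choices $E=\dot F^s_{p,2}$ and $E=\dot F^s_{p,p}$ answer the question of Bourgain and Brezis for every $p\in(1,\infty)$. On quantum tori we treat only the Besov scale. We do not obtain the statement for $W^{1,n}(\mathbb T^n_\theta)$ when $n\geq3$.

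## 3. Convolution with a Gaussian

Convolution has the usual properties:

$$\phi\star(\psi\star x)=(\phi*\psi)\star x,\qquad \partial_i(\phi\star x)=(\partial_i\phi)\star x,\qquad \|\phi\star x\|_q\le\|\phi\|_{L^1}\|x\|_q .$$

It preserves positivity when $\phi\ge0$. In particular $P_t$ is a contraction on each $L_q$. Since $g_t$ is even, $\tau(y\,P_tx)=\tau((P_ty)\,x)$.

The next lemma is a form of Werner's Young inequality [21], see also [13]. For a kernel $\phi$, put

$$\langle\phi\rangle=\sum_{z\in\mathbb Z^n}(1+|z|)\sup_{z+Q}|\phi| .$$

**Lemma 3.1.** *Assume (W) for $j=0$. If $\phi$ is real, $x=x^*\in L_1$ and $1\le q\le\infty$, then*

$$\|\phi\star x\|_q\le\langle\phi\rangle\,\big\|\mathbf 1_Q\star|x|\big\|_q\le\langle\phi\rangle\,\|x\|_1. \tag{8}$$

*Proof.* We have

$$\pm\,\phi\star x\le|\phi|\star|x|\le\sum_z\Big(\sup_{z+Q}|\phi|\Big)\,\alpha_z(\mathbf 1_Q\star|x|).$$

The first inequality follows from Lemma A.1. The positive operator $\mathbf 1_Q\star|x|$ has trace $\|x\|_1$ and, by (W), operator norm at most $\|x\|_1$. This gives the second one. ∎

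Let $j\in J$ and $\ell=2^{-j}$. The triple

$$(\mathcal M,\ \ell^{-n}\tau,\ y\mapsto\alpha_{\ell y}) \tag{9}$$

satisfies (W) at the index $0$. Applying Lemma 3.1 to it, we get

$$\|P_{4^{-j}}x\|_q\le C\,2^{jn/q'}\|x\|_1\qquad(j\in J). \tag{10}$$

This inequality plays the role of the inclusions between Schatten classes in [13].

Finally, let $\kappa$ be the Schwartz function with Fourier transform $\omega(\xi)e^{|\xi|^2}$, and let $\kappa_j=2^{jn}\kappa(2^j\cdot)$. Then

$$\triangle_jx=\kappa_j\star P_{4^{-j}}x,\qquad \|P_{4^{-j}}\triangle_ix\|_q\le Ce^{-c4^{i-j}}\|\triangle_ix\|_q. \tag{11}$$

Both facts are statements about scalar kernels [4, Lemma 2.4]. As in [4, Theorem 2.34], they imply that (3) is equivalent to the Littlewood–Paley norm, with constants independent of $\theta$.

## 4. Proofs

The argument rests on an alternative. If the $L_1$ norm of a field decreases between two distant scales, this decrease pays for its $L_q$ norm, by Lemma 3.1. If it does not, each component is close to a slowly varying sign times a positive operator. The constraint then forces this positive operator to be more spread out than a Dirac mass, so that its normalized $L_q$ norm is much larger at a coarser scale. We prove one inequality containing both cases, and then sum it over the scales.

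Taking real and imaginary parts, we assume that the $L_\beta$ are real and the $F_i$ self-adjoint. This doubles $N$ and preserves the cocanceling condition. We write $\operatorname{Re}x=(x+x^*)/2$.

### 4.1. The estimate at one scale

For $j\in\mathbb Z$, put

$$a_j=2^{-js}\|P_{4^{-j}}F\|_q,\qquad b_j=2^{-j(s+k)}\|LP_{4^{-j}}F\|_q,\qquad m_j=\|P_{4^{-j}}F\|_1 .$$

The sequence $m_j$ is nondecreasing and bounded by $\|F\|_1$.

**Proposition 4.1.** *There are positive integers $\lambda,\rho$ and a constant $C$, depending only on $n$, $L$ and $q$, such that for every $j\in J$*

$$a_{j-1}\le\tfrac14\,(a_j+a_{j-\lambda})+C\,(m_j-m_{j-\rho})+C\,b_j. \tag{12}$$

The rescaling (9) shifts the three sequences by $j$ and multiplies each of them by $\ell^{-n}$. It is therefore enough to treat $j=0$.

Let $K=2^\lambda\ge4$ and $R=2^\rho\geq2$, to be chosen later. Set

$$G=P_1F,\qquad \mu_i=|G_i|,\qquad \mu=\sum_i\mu_i,\qquad \delta=m_0-m_{-\rho},\qquad \mathcal E=R^{-1}a_0+R\,\delta .$$

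By (10), the $G_i$ belong to $L_1\cap\mathcal M$, so all operators below are bounded. Constants denoted by $C$ are independent of $K$ and $R$. Constants denoted by $C_K$ are independent of $R$.

The first lemma recovers the modulus of $G_i$ by multiplication with one fixed operator.

**Lemma 4.2 (Slowly varying signs).** *There are self-adjoint contractions $\Sigma_i\in\mathcal M$ such that, for every kernel $\phi\ge0$,*

$$\big\|\phi\star\mu_i-\operatorname{Re}\big(\Sigma_i\,(\phi\star G_i)\big)\big\|_q\le C\langle\phi\rangle\,\mathcal E. \tag{13}$$

*Proof.* With the convention $\operatorname{sgn}0=1$, define

$$U_i=\operatorname{sgn}G_i,\qquad \Sigma_i=P_{R^2-1}\big(\operatorname{sgn}P_{R^2}F_i\big).$$

Then $\tau(\Sigma_iG_i)=\|P_{R^2}F_i\|_1$, and

$$\|\alpha_y\Sigma_i-\Sigma_i\|_\infty\le\|g_{R^2-1}(\cdot-y)-g_{R^2-1}\|_{L^1}\le C|y|/R. \tag{14}$$

Let $\nu_i=(U_i-\Sigma_i)\mu_i(U_i-\Sigma_i)\geq0$. Since $U_i\mu_i=\mu_iU_i=G_i$ and $\Sigma_i^2\le1$,

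$$\tau(\nu_i)\le2\tau(\mu_i)-2\tau(\Sigma_iG_i)=2\big(\|P_1F_i\|_1-\|P_{R^2}F_i\|_1\big)\le2\delta .$$

We have $\mu_i-\Sigma_iG_i=vw$, with $v=(U_i-\Sigma_i)\mu_i^{1/2}$ and $w=\mu_i^{1/2}U_i$. Here $vv^*=\nu_i$ and $w^*w=\mu_i$. Hence

$$\pm\,2\operatorname{Re}(\mu_i-\Sigma_iG_i)\le R\,\nu_i+R^{-1}\mu_i .$$

Convolve this inequality with $\phi$. Using Lemma A.1, and then Lemma 3.1 for the term containing $\nu_i$, we obtain

$$\big\|\phi\star\mu_i-\operatorname{Re}\big(\phi\star(\Sigma_iG_i)\big)\big\|_q\le\langle\phi\rangle\big(R\,\delta+R^{-1}\|G_i\|_q\big).$$

It remains to take $\Sigma_i$ out of the convolution. The difference is

$$\phi\star(\Sigma_iG_i)-\Sigma_i(\phi\star G_i)=\int\phi(y)\,(\alpha_y\Sigma_i-\Sigma_i)\,\alpha_yG_i\,\mathrm dy .$$

By (14), its norm in $L_q$ is at most $C\langle\phi\rangle R^{-1}\|G_i\|_q$. ∎

The second lemma is the only place where the constraint is used. The polynomial kernel in its proof is a device of Bousquet and Van Schaftingen [9], which we combine with a logarithmic cutoff.

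**Lemma 4.3 (Cancellation).** *There are a smooth function $\phi\ge\mathbf 1_Q$ and smooth real matrix-valued kernels $\Phi$ and $\psi$, supported in $\{|y|\le K\sqrt n\}$ and depending only on $n$, $L$ and $K$, such that*

$$\phi\star G=\Phi\star LG-\psi\star G,\qquad \sup|\psi|\le\frac{C}{\log K}. \tag{15}$$

*Proof.* Since $L$ is cocanceling, the matrices $L_\beta$ have no common kernel. Thus there are matrices $M_\beta$ with $\sum_\beta M_\beta L_\beta=\mathrm{Id}$. Let $\pi(y)=\sum_{|\beta|=k}M_\beta\,y^\beta/\beta!$, so that $\partial^\beta\pi=M_\beta$ for $|\beta|=k$.

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and put

$$\phi(y)=\chi\Big(\frac{\log(|y|/\sqrt n)}{\log K}\Big),\qquad \Phi=\phi\,\pi .$$

Then $|y|^{|\gamma|}\,|\partial^\gamma\phi(y)|\le C/\log K$ for $1\le|\gamma|\le k$. By the Leibniz formula,

$$\Phi\star LG=\sum_\beta\big((\partial^\beta\Phi)L_\beta\big)\star G=\phi\star G+\psi\star G,$$

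where

$$\psi=\sum_\beta\ \sum_{0\ne\gamma\le\beta}\binom\beta\gamma\,(\partial^\gamma\phi)\,(\partial^{\beta-\gamma}\pi)\,L_\beta .$$

The polynomial $\partial^{\beta-\gamma}\pi$ is homogeneous of degree $|\gamma|$, which gives the bound on $\psi$. ∎

*Proof of Proposition 4.1.* Define the coarse average

$$W=K^n\,P_{K^2-1}\,\mu .$$

Since $K^ng_{K^2-1}\ge c>0$ on the ball $B=\{|y|\le2K\sqrt n\}$, we have

$$\mathbf 1_B\star\mu\le CW. \tag{16}$$

Apply Lemma 4.2 to the kernel $g_{K^2-1}$. As $P_{K^2-1}G=P_{K^2}F$ and $n-n/q=s$, it gives

$$K^{-n/q}\|W\|_q\le a_{-\lambda}+C_K\,\mathcal E. \tag{17}$$

Now fix $i$. For $z\in Z=\{0,\dots,K-1\}^n$, let

$$x_z=\mathbf 1_{z+Q}\star\mu_i=\alpha_z(x_0).$$

These are positive operators with the same norms. By (16),

$$\sum_{z\in Z}x_z\le CW. \tag{18}$$

We next find a common majorant of the $x_z$ which is much smaller than $W$. Take $\phi$, $\Phi$ and $\psi$ from Lemma 4.3, and let $h_z$ be the $i$-th component of $\alpha_z(\psi\star G)$. The kernel $\psi(\cdot-z)$ is supported in $B$, and $\pm G_{i'}\le\mu_{i'}$ for every $i'$. Hence (15) and (16) give

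$$\pm h_z\le\frac{C}{\log K}\,W. \tag{19}$$

Apply Lemma 4.2 to the kernel $\phi(\cdot-z)\geq\mathbf 1_{z+Q}$, and insert the identity (15). This yields

$$x_z\le\phi(\cdot-z)\star\mu_i=-\operatorname{Re}(\Sigma_ih_z)+e_z,\qquad \|e_z\|_q\le C_K(\mathcal E+b_0),$$

with $e_z$ self-adjoint. By (19) and Lemma A.1, every $x_z$ therefore satisfies

$$0\le x_z\le H:=\frac{C}{\log K}\,(W+\Sigma_iW\Sigma_i)+\sum_{z'\in Z}|e_{z'}| .$$

The operator $H$ does not depend on $z$, and

$$\|H\|_q\le\frac{C}{\log K}\|W\|_q+C_K(\mathcal E+b_0). \tag{20}$$

For $q<\infty$, Lemma A.2 and (18) give $K^n\|x_0\|_q^q\le C\|W\|_q\|H\|_q^{q-1}$. For $q=\infty$ we simply have $\|x_0\|_\infty\le\|H\|_\infty$. In both cases,

$$K^{n/q}\|x_0\|_q\le C\|W\|_q^{1/q}\|H\|_q^{1/q'}\le C(\log K)^{-1/q'}\|W\|_q+C(\log K)^{1/q}\|H\|_q .$$

Together with (20) and (17), this leads to

$$\|\mathbf 1_Q\star\mu_i\|_q\le C(\log K)^{-1/q'}a_{-\lambda}+C_K(\mathcal E+b_0).$$

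Finally, $P_4F_i=g_3\star G_i$, so the first inequality of (8) gives $\|P_4F_i\|_q\le C\|\mathbf 1_Q\star\mu_i\|_q$. Summing over $i$, we obtain

$$a_{-1}\le C(\log K)^{-1/q'}a_{-\lambda}+C_K\big(R^{-1}a_0+R\,\delta+b_0\big).$$

Since $q>1$, we can choose $K$ so that $C(\log K)^{-1/q'}\le1/4$. We then choose $R$ so that $C_K/R\le1/4$. ∎

### 4.2. Summation over the scales

*Proof of Theorem 1.* Fix $j_0\in J$. For $j_1>j_0$, let $S(j_1)$ be the $\ell^r$ norm of $(a_j)_{j_0\le j\le j_1}$.

By (10), $a_j\le C\|F\|_1$ for $j\ge j_0$. The same bound holds for $j_0-\lambda\le j<j_0$, because $a_j\le2^{\lambda s}a_{j_0}$ for these indices. Moreover, the increments of $m_j$ telescope:

$$\sum_{j\in\mathbb Z}(m_j-m_{j-\rho})\le\rho\,\|F\|_1 .$$

Taking the $\ell^r$ norm of (12) over $j_0<j\le j_1$, we find

$$S(j_1)\le S(j_1-1)+a_{j_1}\le\tfrac12\,S(j_1)+C\|F\|_1+C\|(b_j)_{j\in J}\|_{\ell^r}.$$

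The quantity $S(j_1)$ is finite, so it can be absorbed in the left-hand side. The constant does not depend on $j_0$ or $j_1$, and (4) follows by letting the interval $[j_0,j_1]$ increase to $J$. ∎

### 4.3. Proof of the Sobolev inequalities

*Proof of Theorem 2.* Following [20], define

$$L(\xi)=\det\big(A(\xi)^*A(\xi)\big)\,\mathrm{Id}-A(\xi)\operatorname{adj}\big(A(\xi)^*A(\xi)\big)A(\xi)^*,$$

where $\operatorname{adj}$ denotes the adjugate matrix. This is a homogeneous polynomial. For $\xi\ne0$ it is a nonzero multiple of the orthogonal projection onto $(\operatorname{Ran}A(\xi))^\perp$. Hence $LA=0$, and $L$ is cocanceling because $A$ is canceling. Theorem 1 with $F=Au$ and $r=1$ gives

$$\sum_{j\in J}2^{-jn/q'}\|P_{4^{-j}}Au\|_q\le C\|Au\|_1 .$$

By ellipticity, $\omega(\xi)e^{|\xi|^2}(A(i\xi)^*A(i\xi))^{-1}A(i\xi)^*$ is the Fourier transform of a matrix-valued Schwartz function $\zeta$. With $\zeta_j=2^{jn}\zeta(2^j\cdot)$, we have

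$$\triangle_ju=2^{-jm}\,\zeta_j\star P_{4^{-j}}Au .$$

This proves (5).

Let $v$ be as in the statement. Since $\|\triangle_jv\|_q\le C2^{j(m-1)}\|\triangle_ju\|_q$, Inequality (5) gives

$$\sum_{j\in J}2^{j(1-n/q')}\|\triangle_jv\|_q\le C\|Au\|_1\qquad(1<q\le\infty). \tag{21}$$

Put $q_*=n/(n-1)$, and choose $1<q_0<q_*<q_1<\infty$ with $1/q_0+1/q_1=2/q_*$. The inequality $\|x\|_{L_{q_*,1}}\le C\|x\|_{q_0}^{1/2}\|x\|_{q_1}^{1/2}$ is the classical one, applied to the singular value function of $x$. The exponents of $2^j$ in (21) are opposite for $q=q_0$ and $q=q_1$. Thus the Cauchy–Schwarz inequality yields

$$\sum_{j\in J}\|\triangle_jv\|_{L_{q_*,1}}\le C\|Au\|_1 .$$

It remains to identify the sum of the series $\sum_{j\in J}\triangle_jv$. Let $\Psi_j$ be the kernel whose symbol is $\sum_{i\le j}\omega(2^{-i}\xi)$, extended by $1$ at $\xi=0$. Then $\Psi_j\star v\to v$ in $L_1$ as $j\to\infty$.

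- On $\mathbb R^n_\theta$, Lemma 3.1 and the rescaling (9) give $\|\Psi_j\star v\|_\infty\le C2^{jn}\|v\|_1$, which tends to $0$ as $j\to-\infty$. The sum is $v$.
- On $\mathbb T^n_\theta$, the nonzero frequencies have length at least $2\pi$, so $\Psi_{-1}\star v=\tau(v)1$. The sum is $v-\tau(v)$.

This proves (6). ∎

### 4.4. Triebel–Lizorkin spaces

In this section $\mathcal M=L^\infty(\mathbb R^n)$. We use the inequality of Muckenhoupt and Wheeden [16], see also [1, Section 3.6]. For $0<\sigma<n$, $1<q<\infty$ and $0\le\mu\in L^1$, it states that

$$\big\||\cdot|^{\sigma-n}*\mu\big\|_q\le C\,\Big\|\sup_{\varrho>0}\ \varrho^{\sigma-n}\int_{B(\cdot,\varrho)}\mu\Big\|_q. \tag{22}$$

A classical consequence is that Triebel–Lizorkin norms of negative order of a positive function do not depend on the third index. The next lemma shows that this survives for signed functions, up to the $L^1$ norm.

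**Lemma 4.4.** *Let $1<q<\infty$ and $s=n/q'$. For $f\in L^1(\mathbb R^n)$,*

$$\|f\|_{\dot F^{-s}_{q,1}}\le C\|f\|_{\mathcal B^{-s}_{q,q}}+C\|f\|_1 .$$

*Proof.* Put $t_j=4^{-j}$, $u_j=|P_{t_j}f|$, $a_j=2^{-js}\|u_j\|_q$ and $m_j=\|u_j\|_1$. Let $\sigma=s/2$. For a finite set $I\subset\mathbb Z$, let $\mu=\sum_{i\in I}2^{-i\sigma}u_i$.

The kernels in (11) satisfy $|\kappa_i(y)|\le C2^{i\sigma}|y|^{\sigma-n}$. Therefore

$$\sum_{i\in I}2^{-is}|\triangle_if|\le C\,|\cdot|^{\sigma-n}*\mu .$$

The supremum in (22) is at most $C\sup_j2^{-j\sigma}P_{2t_j}\mu$. Bounding this supremum by the $\ell^q$ norm in $j$, we get

$$\Big\|\sum_{i\in I}2^{-is}|\triangle_if|\Big\|_q\le C\,\Big\|\big(2^{-j\sigma}\|P_{2t_j}\mu\|_q\big)_j\Big\|_{\ell^q}. \tag{23}$$

If $i\le j$, then $\|P_{2t_j}u_i\|_q\le2^{is}a_i$. If $i>j$, the function $P_{t_j-t_i}u_i-u_j$ is nonnegative and has integral $m_i-m_j$. Applying $P_{t_j+t_i}$ to it and using (10), we find

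$$\|P_{2t_j}u_i\|_q\le2^{js}a_j+C\,2^{js}(m_i-m_j).$$

Consequently,

$$2^{-j\sigma}\|P_{2t_j}\mu\|_q\le\sum_{h\ge0}2^{-h\sigma}a_{j-h}+C\sum_{h\ge1}2^{-h\sigma}\big(a_j+m_{j+h}-m_j\big).$$

Since $\sum_j(m_{j+h}-m_j)\le h\|f\|_1$, the right-hand side of (23) is at most $C\|a\|_{\ell^q}+C\|f\|_1$. We conclude by letting $I$ increase to $\mathbb Z$. ∎

*Proof of Theorem 3.* Assume first that the Fourier transform of $F$ has compact support in $\mathbb R^n\setminus\{0\}$, so that $\mathcal N=\|F\|_{\dot F^{-s}_{q,1}}$ is finite. Lemma 4.4 and Theorem 1 with $r=q$ give

$$\mathcal N\le C\|F\|_1+C\|LF\|_{\dot B^{-s-k}_{q,q}}.$$

For nonnegative numbers, $\sum_jv_j^q\le(\sum_jv_j)(\sup_jv_j)^{q-1}$. Hölder's inequality and the boundedness of $L$ from $\dot F^{-s}_{q,1}$ to $\dot F^{-s-k}_{q,1}$ then yield

$$\|LF\|_{\dot B^{-s-k}_{q,q}}\le\|LF\|_{\dot F^{-s-k}_{q,1}}^{1/q}\,\|LF\|_{\dot F^{-s-k}_{q,\infty}}^{1/q'}\le C\,\mathcal N^{1/q}\,\|LF\|_{\dot F^{-s-k}_{q,\infty}}^{1/q'}.$$

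By Young's inequality, the factor $\mathcal N^{1/q}$ can be absorbed, and (7) follows.

For general $F$, apply this to $F^{(h)}=\sum_{|j|\le h}\triangle_jF$, which satisfies $\|F^{(h)}\|_1\le C\|F\|_1$. The block $\triangle_jLF^{(h)}$ equals $\triangle_jLF$ or $0$, except for four values of $j$, at which its $L^q$ norm is at most $C\|\triangle_jLF\|_q$. Thus the right-hand side of (7) for $F^{(h)}$ is bounded by a constant times the one for $F$. Letting $h\to\infty$ finishes the proof. ∎

### 4.5. Duality

*Proof of Theorem 4.* Let $L=\mathrm d^*$ be the transpose of $\mathrm d$, acting on $l$-forms. Up to a sign, its symbol is the interior product with $\xi$. A nonzero form of degree $l\ge1$ is not annihilated by all interior products, so $L$ is cocanceling.

Denote by $E^\sigma$ the scale of spaces with indices $(p,r)$ for which $E^s=E$. Denote by $E_*^\sigma$ the scale of the same type with indices $(p',r')$. The space $E^\sigma$ is the dual of $E_*^{-\sigma}$, see [19, 22].

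As test forms we take trigonometric polynomials on $\mathbb T^n_\theta$, and forms whose Fourier transform lies in $C_c^\infty(\mathbb R^n\setminus\{0\})$ on $\mathbb R^n$. Apply Theorem 1 in the Besov cases, or Theorem 3 in the Triebel–Lizorkin case, with $q=p'$. For every test form $F$ this gives

$$|\langle X,F\rangle|\le C\|X\|_E\,\|F\|_{E_*^{-s}}\le C\|X\|_E\,\big(\|F\|_1+\|\mathrm d^*F\|_{E_*^{-s-1}}\big).$$

Hence $(F,\mathrm d^*F)\mapsto\langle X,F\rangle$ is a bounded linear form on a subspace of $L_1\oplus E_*^{-s-1}$. By the Hahn–Banach theorem, there are an $l$-form $Y$ and an $(l-1)$-form $V$ such that

$$\langle X,F\rangle=\langle Y,F\rangle+\langle V,\mathrm d^*F\rangle,\qquad \|Y\|_\infty+\|V\|_{E^{s+1}}\le C\|X\|_E .$$

This means that $Y=X-\mathrm dV$. Therefore $\mathrm dY=\mathrm dX$, and $\|Y\|_E\le\|X\|_E+C\|V\|_{E^{s+1}}\le C\|X\|_E$. ∎

## Appendix A. Operator inequalities

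We collect the two elementary facts used above. The operators $h$, $H$ and $x_z$ belong to $L_1\cap\mathcal M$.

**Lemma A.1.** *Let $h$ be self-adjoint with $\pm h\le H$, and let $\Sigma$ be a self-adjoint contraction. Then*

$$\pm\operatorname{Re}(\Sigma h)\le\tfrac12(H+\Sigma H\Sigma),\qquad \|h\|_q\le\|H\|_q\quad(1\le q\le\infty).$$

*Proof.* The first inequality follows from the identity

$$4\operatorname{Re}(\Sigma h)=(1+\Sigma)h(1+\Sigma)-(1-\Sigma)h(1-\Sigma),$$

after bounding $\pm h$ by $H$ in each term. Choosing $\Sigma=\operatorname{sgn}h$ gives $|h|\le\frac12(H+\Sigma H\Sigma)$, which implies the second one. ∎

**Lemma A.2.** *Let $1<q<\infty$, and let $(x_z)$ be a finite family with $0\le x_z\le H$. Then*

$$\sum_z\|x_z\|_q^q\le\Big\|\sum_zx_z\Big\|_q\,\|H\|_q^{q-1}.$$

*Proof.* By summation and Hölder's inequality, it suffices to prove that $0\le x\le H$ implies $\tau(x^q)\le\tau(xH^{q-1})$. For $q\le2$, this follows from the operator monotonicity of $t\mapsto t^{q-1}$.

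For $q>2$, fix $\eta>1$ and let $e_i$ be the spectral projection of $x$ on $[\eta^i,\eta^{i+1})$. It has finite trace, and $\tau(e_iH)\ge\tau(e_ix)\ge\eta^i\tau(e_i)$. When $e_i\ne0$, Jensen's inequality for the state $\tau(e_i\,\cdot\,)/\tau(e_i)$ gives $\tau(e_iH^{q-1})\ge\eta^{i(q-1)}\tau(e_i)$. Hence

$$\tau(xH^{q-1})\ge\sum_i\eta^i\,\tau(e_iH^{q-1})\ge\sum_i\eta^{iq}\,\tau(e_i)\ge\eta^{-q}\,\tau(x^q).$$

We conclude by letting $\eta\to1$. ∎
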